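\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\cN}{\mathcal{N}}

\title{On the Monodromy of Multi-Parameter Families of K3 Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Griffiths and Schmid asked whether the monodromy group of an algebraic family is arithmetic. For families of K3 surfaces with one modulus this can fail, even when there is a maximally unipotent degeneration.

We show that every polarized integral variation of Hodge structure of K3 type with at least two moduli and a maximally unipotent degeneration has arithmetic monodromy. Nothing is assumed about the codimension or the position of the family in its moduli space. A degeneration of type II is also enough, if its elliptic curve has no complex multiplication or if the number of moduli exceeds half the dimension of the period domain. The proof combines Hartogs' theorem at a cusp with an arithmeticity criterion for orthogonal groups which needs only two commuting unipotent elements.
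\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a smooth connected complex quasi-projective variety. A polarized integral variation of Hodge structure on $S$ is of \emph{K3 type} if it has weight two and $h^{2,0}=1$. Examples are the primitive second cohomology of a smooth projective family of K3 surfaces, abelian surfaces or hyperk\"ahler manifolds, and a Tate twist of the primitive middle cohomology of a family of cubic fourfolds.

Let $T$ be the lattice orthogonal to the Hodge classes at a very general point of $S$. We choose the sign of the polarization $(\ ,\ )$ so that $T$ has signature $(2,n)$. The group $\pi_1(S)$ preserves $T$ and acts on its orthogonal complement through a finite group. We therefore call the image $\Gamma$ of $\pi_1(S)$ in the isometry group $\OO(T)$ of the lattice the \emph{monodromy group}. The \emph{number of moduli} $m$ is the generic rank of the period map, so $m\le n$.

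The Zariski closure of $\Gamma$ is governed by the following theorem (\cite{Za83}, cf.\ \cite[Chapter 3]{Hu16}, and \cite[Theorem 1]{An92}).

\begin{thm}[Zarhin; Deligne, Andr\'e]\label{closure}
At a very general point of $S$, the endomorphism algebra $E$ of the Hodge structure $T_\Q$ is a number field, and if $E=\Q$ then the Hodge group is the special orthogonal group of $T_\Q$. The identity component of the Zariski closure of $\Gamma$ is a normal subgroup of the Hodge group.
\end{thm}

The group $\Gamma$ is \emph{arithmetic} if it has finite index in the group of integral points of its Zariski closure, and \emph{thin} otherwise. Griffiths and Schmid \cite{GS75} asked whether monodromy groups are arithmetic. Some are not, and the problem has become that of deciding for which families the answer is positive; see Sarnak \cite{Sa14}.

On the thin side, there are the examples of Deligne and Mostow \cite{DM86} and of Nori \cite{No86}, and the hypergeometric groups of Brav and Thomas \cite{BT14} and of Fuchs, Meiri and Sarnak \cite{FMS14}. Some of the examples in \cite{DM86} have two or three moduli and also have cusps. So, for general Hodge numbers, these two properties do not force arithmeticity.

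On the arithmetic side, there are the universal families of complete intersections (Beauville \cite{Be86}, using work of Ebeling and Janssen), many families of cyclic covers of the line \cite{Ve14}, and many hypergeometric groups, both symplectic \cite{SiVe14,BDN} and orthogonal \cite{Ve17,BS19}. These proofs work with explicit generators or vanishing cycles. For K3 type, arithmeticity is also classical when $m=n$, since the period map is then dominant, and it passes to sufficiently general linear sections by the Lefschetz theorem. We know of no earlier result for arbitrary families with $m<n$.

Our theorem is such a result. A \emph{degeneration} is a holomorphic map from a punctured disc to $S$. Let $N$ be the logarithm of the unipotent part of its monodromy. The degeneration has
\begin{itemize}
\item \emph{type I} if $N=0$;
\item \emph{type II} if $N\ne0$ and $N^2=0$; the limit Hodge structure on the image of $N$ is then that of an elliptic curve, defined up to isogeny;
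\item \emph{type III}, or is \emph{maximally unipotent}, if $N^2\neq0$.
\end{itemize}

\begin{thm}\label{main}
Consider a variation of K3 type with $m\ge2$ moduli. Suppose that it has
\begin{enumerate}
\item a degeneration of type III; or
\item a degeneration of type II whose elliptic curve has no complex multiplication; or
\item a degeneration of type II, and $m>n/2$.
\end{enumerate}
Then $\Gamma$ has finite index in $\OO(T)$. In particular, it is arithmetic.
\end{thm}

For example, let $F_t$ be any algebraic curve of quartic forms such that the surfaces $x_0x_1x_2x_3+sF_t=0$ are generically smooth and have two moduli. The limit $s\to0$ has type III, so the monodromy of this family is arithmetic, however special the curve may be.

Theorem \ref{main} also gives a Lefschetz theorem which needs no positivity hypothesis. A \emph{special divisor} below is the locus of periods orthogonal to a non-zero lattice vector.

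\begin{cor}\label{lefschetz}
Let $X$ be the quotient of the period domain of a lattice of signature $(2,n)$ by a neat arithmetic group. Let $Z\subset X$ be an irreducible closed subvariety of dimension at least two which lies in no special divisor. Suppose that the Baily--Borel closure of $Z$ contains a zero-dimensional boundary component, or that $Z$ is non-compact and $\dim Z>n/2$. Then the image of $\pi_1(Z^{\mathrm{sm}})$ has finite index in $\pi_1(X)$.
\end{cor}

Indeed, $T$ is the whole lattice for the tautological variation on the smooth locus $Z^{\mathrm{sm}}$, and Table \ref{types} below translates the hypotheses into those of Theorem \ref{main}.

The method is the one which Bajpai and Singh \cite{BS19} apply to hypergeometric groups in $\OO(3,2)$. Starting from a few unipotent elements, they take conjugates and commutators until they have a lattice in the unipotent radical of the stabilizer of an isotropic line. A theorem of Raghunathan and Venkataramana then gives arithmeticity. We show that two suitable elements are always enough to start from. Write $a\wedge b$ for the endomorphism $x\mapsto(a,x)b-(b,x)a$.

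\begin{thm}\label{criterion}
Let $T$ be a lattice of signature $(p,q)$ with $p,q\ge2$ and $p+q\ge5$, and let $\Gamma\subset\SO(T)$ be Zariski dense in the special orthogonal group. Let $e\in T_\Q$ be a non-zero isotropic vector, and let $V_0\subset e^\perp/\Q e$ be a plane on which the form is neither definite nor identically zero. If $\Gamma$ contains $\exp(e\wedge v_1)$ and $\exp(e\wedge v_2)$ for some basis $v_1,v_2$ of $V_0$, then $\Gamma$ has finite index in $\OO(T)$.
\end{thm}

The geometric part of the argument also applies to abelian varieties with real multiplication.

\begin{thm}\label{hilbert}
Let $K$ be a totally real field of degree $g\ge2$ with no subfields other than $\Q$ and $K$, for instance a field of prime degree. Let $\Gamma_0\subset\SL_2(\mathcal O_K)$ be neat and of finite index, and let $Z\subset\Gamma_0\backslash\HH^g$ be an irreducible closed non-compact subvariety of dimension at least two. Then the image of $\pi_1(Z^{\mathrm{sm}})$ has finite index in $\Gamma_0$.
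\end{thm}

In each non-constant case which Theorem \ref{main} leaves out, $\Gamma$ can have infinite index in $\OO(T)$ (Table \ref{remaining}). For $m=1$ it can be thin. In the other two cases of that table we do not know whether it can be thin.

\section{Tables}

Let $D$ be a connected component of the period domain of $T$, let $\Gamma_0\subset\SO(T)$ be a neat subgroup of finite index preserving $D$, and put $X=\Gamma_0\backslash D$. The Baily--Borel compactification $X^*$ \cite{BB66} adds to $X$ finitely many points, which we call \emph{cusps}, and finitely many open modular curves, which we call \emph{boundary curves}. They correspond to the orbits of rational isotropic lines and planes. The closure of each boundary curve contains a cusp.

A holomorphic map from a punctured disc to $X$ has unipotent monodromy $\exp N$, and it extends to a map from the disc to $X^*$ \cite{Bo72}. Table \ref{types} records the standard relation between $N$ and the limit point, which comes from the nilpotent orbit theorem \cite{Sc73} (cf.\ \cite{Sc87}).

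{\renewcommand{\arraystretch}{1.4}
\begin{table}[h]
\small\centering
\caption{The three types of degeneration.}\label{types}
\begin{tabular}{|c|p{5.2cm}|p{5.2cm}|}
\hline
Type & $N$ & Limit in $X^*$\\ \hline
I & $0$ & a point of $X$\\ \hline
II & $e\wedge a$, where $\Pi=\Q e\oplus\Q a$ is an isotropic plane & the point of the boundary curve of $\Pi$ given by the elliptic curve\\ \hline
III & $e\wedge v$, where $e\ne0$ is isotropic, $v\perp e$ and $(v,v)>0$ & the cusp of $\Q e$\\ \hline
\end{tabular}
\end{table}

\begin{table}[h]
\small\centering
\caption{The non-constant variations not covered by Cases 1, 2 and 3 of Theorem \ref{main}.}\label{remaining}
\begin{tabular}{|c|p{6cm}|p{4.4cm}|}
\hline
No. & Description & Example with $[\OO(T):\Gamma]=\infty$\\ \hline
4 & $m=1$ & a Hecke triangle group (thin)\\ \hline
5 & $2\le m\le n/2$; type III does not occur; type II occurs, always with complex multiplication & a non-compact ball quotient (arithmetic)\\ \hline
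6 & $m\ge2$; only type I occurs & a compact Shimura subvariety (arithmetic)\\ \hline
\end{tabular}
\end{table}}

For No.\ 4, the triangle group of signature $(2,5,\infty)$ lies in the Hilbert modular group of $\Q(\sqrt5)$ and admits an equivariant holomorphic map $\HH\to\HH^2$ \cite{CW90}. This gives a variation with $m=1$, $n=2$ and a degeneration of type III. Its monodromy is Zariski dense, and it is thin because its projection to one factor is discrete. For No.\ 5, take for $T$ a Hermitian lattice of signature $(1,n/2)$ over an imaginary quadratic field, with $n\ge4$ even. The associated ball quotient has $m=n/2$, so the bound $n/2$ in Theorem \ref{main} and Corollary \ref{lefschetz} is sharp. For No.\ 6, take the Shimura variety of a quadratic space over a real quadratic field, with signatures $(2,m)$ and $(0,m+2)$ at the two real places.

\section{Proof of Theorem \ref{criterion}}\label{sec:criterion}

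\subsection*{Strategy}
We use the following theorem. It is due to Vaserstein \cite{Va72} for $\SL_2$, to Tits for Chevalley groups, and to Raghunathan \cite{Ra92} and Venkataramana \cite{Ve94} in general; see \cite[Theorem 1]{Ve22}.

\begin{thm}\label{RV}
Let $G$ be a connected almost $\Q$-simple group of real rank at least two. Let $U$ and $U^-$ be the unipotent radicals of two opposite proper parabolic $\Q$-subgroups. A subgroup of $G(\Z)$ which contains finite index subgroups of $U(\Z)$ and $U^-(\Z)$ has finite index in $G(\Z)$.
\end{thm}

Put $J=e^\perp/\Q e$. The stabilizer of $\Q e$ has unipotent radical $U=\exp(e\wedge J)$. We combine the two given elements of $U$ with a conjugate of one element of the group they generate, and obtain a new element of $U$. Zariski density shows that these new elements span $U$.

\subsection*{Notation}
Let $\cN$ be the set of nilpotent $A\in\mathfrak{so}(T_\Q)$ such that $\exp(kA)\in\Gamma$ for some integer $k\ge1$. It is stable under rational scalars and under conjugation by $\Gamma$. For an isometry $\gamma$ and for $A\in\mathfrak{so}(T_\Q)$ we have
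\[
\gamma(a\wedge b)\gamma^{-1}=\gamma a\wedge\gamma b,\qquad [A,a\wedge b]=Aa\wedge b+a\wedge Ab .
\]

\begin{rmk}\label{malcev}
Let $U'$ be a unipotent $\Q$-subgroup, and let $U''$ be the Zariski closure of $\Gamma\cap U'$. Then $\Gamma\cap U'$ has finite index in $U''(\Z)$ \cite[Chapter II]{Ra72}. Hence $\cN\cap\operatorname{Lie}U'$ is the rational Lie algebra of $U''$. In particular, it is closed under sums and brackets.
\end{rmk}

Thus $V=\{v\in J: e\wedge v\in\cN\}$ is a subspace containing $V_0$. It is enough to show that $V=J$. For then $\Gamma$ contains a finite index subgroup of $U(\Z)$, and Theorem \ref{RV} applies to $U$ and $\gamma U\gamma^{-1}$, for any $\gamma\in\Gamma$ with $(\gamma e,e)\neq0$.

Choose $a\in e^\perp$ representing a non-zero vector of $V_0$, and choose it isotropic if this is possible. For $\gamma$ with $(\gamma e,e)\ne0$, put
\[
f=\frac{\gamma e}{(\gamma e,e)},\qquad z=z(\gamma)=\gamma a-(\gamma a,e)f .
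\]
Then $f$ is isotropic, $(e,f)=1$, and $z$ is a non-zero vector orthogonal to $e$ and $f$, with $(z,z)=(a,a)$. Once $\gamma$ is fixed, we identify $J$ with $\{e,f\}^\perp$. Conjugating $e\wedge a$ by $\gamma$ gives
\begin{equation}\label{opposite}
f\wedge z\in\cN\qquad\text{if }\gamma\in\Gamma .
\end{equation}

The map $\gamma\mapsto z(\gamma)\bmod e$ is a morphism from a dense open subset of the special orthogonal group to the quadric
\[
\Sigma=\{z\in J_\C\setminus\{0\}:(z,z)=(a,a)\}.
\]
It is equivariant for left multiplication by the stabilizer of $e$. Since $\dim J\geq3$, the group $\SO(J_\C)$ is transitive on $\Sigma$. So the morphism is surjective, and $\Sigma$ is irreducible and spans $J_\C$. It follows that the vectors $z(\gamma)$ with $\gamma\in\Gamma$ are Zariski dense in $\Sigma$. We are reduced to showing:

\smallskip
\noindent$(*)$ \emph{If $\gamma\in\Gamma$ and $z=z(\gamma)$ lies outside a fixed finite union of proper subspaces of $J$, then $z\in V$.}

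\subsection{The case where $V_0$ contains an isotropic line}
Here $z$ is isotropic. The form on $V_0$ is not zero, so $V_0$ has at most two isotropic lines. Assume that $z$ is orthogonal to neither of them, and choose a non-zero $w\in V_0\cap z^\perp$. Then $(w,w)\ne0$.

Put $A=e\wedge w$, $B=f\wedge z$ and $\Pi=\Q z\oplus\Q e$. Both $A$ and $B$ lie in $\cN$, and both map each term of the flag
\[
0\subset\Q z\subset\Pi\subset\Pi^\perp\subset z^\perp\subset T_\Q
\]
into the preceding term. By Remark \ref{malcev}, the Lie algebra they generate lies in $\cN$. Since $Af=w$, $Aw=-(w,w)e$ and $Az=0$, we have
\[
[A,B]=w\wedge z,\qquad [A,[A,B]]=-(w,w)\,e\wedge z .
\]
Hence $z\in V$.

\subsection{The case where $V_0$ is anisotropic}
Here $V_0$ is indefinite and $(z,z)\neq0$. Assume that $z$ is not orthogonal to $V_0$. By \eqref{opposite}, after replacing $z$ by a multiple we have $s=\exp(f\wedge z)\in\Gamma$. For $x\in J$,
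\begin{equation}\label{formulas}
s^{\pm1}e=e\pm z-\tfrac12(z,z)f,\qquad s^{\pm1}x=x\mp(z,x)f .
\end{equation}
The vector $y=se$ is isotropic, and $(e,y)=-\frac12(z,z)\ne0$. Put
\[
W=\Q e\oplus V_0\oplus\Q y .
\]
The orthogonal complement in $W$ of the hyperbolic plane $\Q e\oplus\Q y$ consists of the vectors
\[
x'=x+c(x)e,\qquad x\in V_0,\quad c(x)=\frac{2(x,z)}{(z,z)},
\]
and is isometric to $V_0$. So $W$ has signature $(2,2)$ and non-square discriminant. Let $H$ be its special orthogonal group, acting trivially on $W^\perp$. It is isogenous to the restriction of scalars of $\SL_2$ from a real quadratic field. Thus it is almost $\Q$-simple, of real rank two and $\Q$-rank one.

The stabilizer of $\Q e$ in $H$ has unipotent radical $U_H=\exp(e\wedge V_0)$, and $\Gamma$ contains a finite index subgroup of $U_H(\Z)$. Choose a non-zero $w\in V_0\cap z^\perp$. Then $sw=w$, so
\[
y\wedge w=s(e\wedge w)s^{-1}\in\cN .
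\]
Hence $h=\exp(k\,y\wedge w)$ lies in $\Gamma\cap H$ for some $k\geq1$. The component of $he$ in $V_0$ is $k(y,e)w\neq0$, so $h$ moves the line $\Q e$, and $hU_Hh^{-1}$ is opposite to $U_H$. By Theorem \ref{RV}, the group $\Gamma\cap H$ has finite index in $H(\Z)$.

Therefore $\cN$ contains every rational nilpotent element of $\operatorname{Lie}H$, and in particular $y\wedge x'$ for all $x\in V_0$. By \eqref{formulas}, $s^{-1}x'=x-c(x)z+c(x)e$. Conjugating by $s^{-1}$, we obtain
\[
e\wedge\big(x-c(x)z\big)\in\cN .
\]
Taking $x$ with $c(x)\neq0$ gives $z\in V$. This proves $(*)$ and Theorem \ref{criterion}.\qed

\begin{rmk}
The first case is close to Venkataramana's criterion with the two highest root groups \cite[Theorem 3.5]{Ve87}. For a split plane $V_0$ and $p+q=5$, it amounts to the criterion with two commuting transvections in $\mathrm{Sp}_4$, which Bajpai, Dona and Nitsche \cite[Lemma 1]{BDN} deduce from \cite{SiVe14}. In the second case, the idea of conjugating by one unipotent element, so as to land in a smaller group where Vaserstein's theorem applies, is taken from the treatment of $\SL_2$ over CM fields by Sharma and Venkataramana \cite[Section 2.2]{ShVe05}.
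\end{rmk}

\section{Proof of Theorem \ref{main}}\label{sec:main}

\subsection*{Strategy}
We first check that $\Gamma$ is Zariski dense. A degeneration supplies one of the two unipotent elements required by Theorem \ref{criterion}, and we find the other in the local fundamental group of the period image at a boundary point. At a cusp it comes from the following form of Hartogs' theorem, used as in Koecher's principle. An \emph{arc} through a point $p$ is a non-constant holomorphic map from a disc which sends the centre to $p$.

\begin{lem}\label{hartogs}
Let $p$ be a point of a connected normal complex space $\Omega$ of dimension at least two. Let $\ell$ be a multivalued holomorphic function on $\Omega\setminus\{p\}$ whose branches differ by integers. Then the restriction of $\ell$ to any arc through $p$ has trivial monodromy around the centre.
\end{lem}

\begin{proof}
The functions $\exp(2\pi i\ell)$ and $\exp(-2\pi i\ell)$ are single-valued. By normality they extend holomorphically over $p$, and their product is still $1$. So $\exp(2\pi i\ell)$ does not vanish at $p$, and its winding number on a small circle in the arc is zero.
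\end{proof}

\subsection*{Notation}
Replacing $S$ by a finite \'etale cover changes neither the hypotheses nor the conclusion. So we may assume that $\Gamma\subset\Gamma_0$, and that $\Gamma$ commutes with the field $E$ of Theorem \ref{closure}, on which it acts by automorphisms. The period map $S\to X$ is algebraic \cite{Bo72}. Let $\overline Z\subset X^*$ be the closure of its image, a projective variety of dimension $m$. Let $Y\to\overline Z$ be the normalization, let $Y^\circ\subset Y$ be the preimage of $X$, and put $\partial Y=Y\setminus Y^\circ$.

The period map lifts to a dominant morphism $S\to Y^\circ$. Over a dense Zariski open set this is a topological fibration whose fibres have finitely many components. Since $Y^\circ$ is normal, the fundamental group of that open set surjects onto $\pi_1(Y^\circ)$. Hence $\Gamma$ has finite index in the image of $\pi_1(Y^\circ)$ in $\Gamma_0$. From now on we write $\Gamma$ for this larger group, and define $\cN$ from it as in Section \ref{sec:criterion}.

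If $n=2$, then $Y^\circ=X$ and $\Gamma=\Gamma_0$. We therefore assume that $n\ge3$.

\begin{rmk}\label{arcs}
Through every $p\in\partial Y$ there are arbitrarily small arcs meeting $\partial Y$ only at the centre; take a branch of an algebraic curve through $p$ which is not contained in $\partial Y$. By Table \ref{types}, such an arc has non-trivial unipotent monodromy, and it has type III exactly when $p$ lies over a cusp.
\end{rmk}

\subsection{Zariski density}
The field $E$ acts by endomorphisms of the variation, and so it acts on the limit mixed Hodge structure of each degeneration. In Case 1 it acts on the rational line $\operatorname{im}N^2$, so $E=\Q$. In Cases 2 and 3 it embeds in the endomorphism algebra of the elliptic curve, which gives $E=\Q$ in Case 2. If $E\ne\Q$ in Case 3, then $E$ is imaginary quadratic. The line $H^{2,0}$ then stays in an eigenspace of $E$, of dimension $(n+2)/2$. This gives $m\le n/2$, contrary to the hypothesis.

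So $E=\Q$ in all cases. The special orthogonal group is almost simple because $n\ge3$, and $\Gamma$ is infinite. By Theorem \ref{closure}, $\Gamma$ is Zariski dense.

\subsection{Arithmeticity in Case 1}\label{case1}
Apart from Zariski density, we use only that $\overline Z$ contains a cusp. Let $p\in\partial Y$ lie over it, and let $\Omega$ be a small connected neighbourhood of $p$ in $Y$. The set $\Omega^\circ=\Omega\cap Y^\circ$ is connected, because $Y$ is normal. Let $\Gamma_p\subset\Gamma$ be the image of $\pi_1(\Omega^\circ)$. By the definition of the topology of $X^*$, the group $\Gamma_p$ stabilizes an isotropic line $\Q e$. By neatness it fixes $e$.

The space $J=e^\perp/\Q e$ has signature $(1,n-1)$. Choose a rational isotropic vector $f$ with $(e,f)=1$, and identify $J$ with $\{e,f\}^\perp$. Each point of $D$ is spanned by a unique vector
\[
f+\zeta-\tfrac12(\zeta,\zeta)e,\qquad\zeta\in J_\C .
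\]
In the coordinate $\zeta$, the element $\exp(e\wedge v)$ acts as translation by $v$.

Take an arc through $p$ as in Remark \ref{arcs}. Its monodromy lies in $\Gamma_p$ and has the form $\exp(e'\wedge v)$, with $e'$ isotropic, $v\perp e'$ and $(v,v)>0$. The fixed space $\{e',v\}^\perp$ of this element is negative semi-definite with radical $\Q e'$. It contains $e$, so we may take $e'=e$. Thus
\[
V=\{x\in J:e\wedge x\in\cN\}
\]
contains the positive vector $v$. We claim that $\dim V\ge2$.

Suppose that $V=\Q v$. The image of $\Gamma_p$ in the orthogonal group of $J$ preserves a lattice and the line $V$, whose orthogonal complement is negative definite. So this image is finite, and by neatness it is trivial. Hence $\Gamma_p\subset\exp(e\wedge J)$, and so $\Gamma_p\subset\exp(e\wedge V)$. Being discrete and non-trivial, $\Gamma_p$ is generated by $\exp(e\wedge v_0)$ for some non-zero $v_0\in\Q v$.

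Every non-trivial element of $\Gamma_p$ now has type III. By Remark \ref{arcs}, every point of $\Omega\cap\partial Y$ lies over a cusp. There are only finitely many such points, so after shrinking $\Omega$ we have $\Omega^\circ=\Omega\setminus\{p\}$. On this set,
\[
\ell=\frac{(\zeta,v_0)}{(v_0,v_0)}
\]
is a multivalued holomorphic function whose branches differ by integers. Around the chosen arc it changes by $(v,v_0)/(v_0,v_0)\neq0$. Since $m\ge2$, this contradicts Lemma \ref{hartogs}, and the claim follows.

Let $V_0\subset V$ be a plane containing $v$. Since $J$ has signature $(1,n-1)$, this plane has signature $(1,1)$. By Theorem \ref{criterion}, $\Gamma$ has finite index in $\OO(T)$.

\subsection{Arithmeticity in Cases 2 and 3}
By Section \ref{case1}, we may assume that $\overline Z$ contains no cusp. It then contains no boundary curve, so $\overline Z\setminus X$ is finite. Let $\tau\in\overline Z$ be the limit of the given degeneration. It lies on the boundary curve of an isotropic plane $\Pi=\Q e\oplus\Q a$.

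The space $\Lambda=\Pi^\perp/\Pi$ is negative definite of dimension $n-2$. The unipotent radical $U_\Pi$ of the stabilizer of $\Pi$ has Lie algebra $\Pi\wedge\Pi^\perp$. Its centre is $\Q\,e\wedge a$, and the quotient by the centre is $\Pi\otimes\Lambda$.

We recall the structure over $\tau$ of a smooth projective toroidal compactification $\widehat X\to X^*$ (\cite{AMRT}; cf.\ \cite[Section 2]{GHS07}). The fibre over $\tau$ is an abelian variety $A$. Near $A$, the boundary is a smooth divisor, fibred in abelian varieties over a disc in the boundary curve. A punctured tubular neighbourhood of this piece of the boundary has fundamental group $\Gamma_0\cap U_\Pi$. The loop around the divisor generates the centre of this group, and the quotient by the centre is $\pi_1(A)$. The resulting identification
\[
H_1(A,\Q)=\Pi\otimes\Lambda
\]
is one of Hodge structures, where $\Pi$ carries the Hodge structure of the first homology of the elliptic curve and $\Lambda$ the trivial one.

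Let $\widehat Z$ be the closure of $\overline Z\cap X$ in $\widehat X$. It meets the boundary divisor in pure dimension $m-1$. The intersection meets $A$ and lies in finitely many fibres, so it has a component $F\subset A$ of dimension $m-1$. Take a projective resolution of $\widehat Z$ in which the boundary has simple normal crossings, and let $\widetilde F$ be a boundary component mapping onto $F$. The complement of the boundary in this resolution maps to $Y^\circ$.

Any loop in $\widetilde F$ can be moved off the other boundary components, and then pushed off $\widetilde F$ inside a tubular neighbourhood. After replacing $\Pi$ by a $\Gamma_0$-translate to allow for base points, we find that the image of $\Gamma\cap U_\Pi$ in $\pi_1(A)$ contains the image of $\pi_1(\widetilde F)$. Moreover, a small loop around $\widetilde F$ gives a non-trivial central element of $U_\Pi$ lying in $\Gamma$. By Remark \ref{malcev}, $\cN$ contains the full preimage in $\Pi\wedge\Pi^\perp$ of
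\[
M=\operatorname{im}\big(H_1(\widetilde F,\Q)\to H_1(A,\Q)\big)\subset\Pi\otimes\Lambda .
\]
The space $M$ is the rational first homology of the image of the Albanese variety of $\widetilde F$ in $A$. This abelian subvariety contains a translate of $F$. Hence $M$ is a Hodge substructure, and
\[
\dim_\Q M\ge2(m-1)>0 .
\]

In Case 2, the Hodge structure $\Pi$ has endomorphism algebra $\Q$, so $M=\Pi\otimes\Lambda'$ for a non-zero subspace $\Lambda'\subset\Lambda$. In Case 3, we have $\dim M>n-2$, while $e\otimes\Lambda$ has codimension $n-2$ in $\Pi\otimes\Lambda$. In both cases $M$ meets $e\otimes\Lambda$ non-trivially. Therefore
\[
e\wedge a\in\cN,\qquad e\wedge w\in\cN\quad\text{for some }w\in\Pi^\perp\setminus\Pi .
\]
The vectors $a$ and $w$ span a plane $V_0\subset e^\perp/\Q e$, with $(a,a)=0$ and $(w,w)<0$. Theorem \ref{criterion} applies, and Theorem \ref{main} is proved.\qed

\section{Proof of Theorem \ref{hilbert}}

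Let $Y$ be the normalization of the Baily--Borel closure of $Z$, and let $Y^\circ$ be the preimage of $Z$. Since $Y^\circ$ is normal, $\pi_1(Z^{\mathrm{sm}})$ and $\pi_1(Y^\circ)$ have the same image $\Gamma\subset\Gamma_0$. The set $Y\setminus Y^\circ$ is finite and non-empty. Choose a point $p$ in it, and let $\Gamma_p\subset\Gamma$ be the monodromy group of a small punctured neighbourhood of $p$.

Move the corresponding cusp to infinity by an element of $\SL_2(K)$. Then $\Gamma_p$ acts on $\HH^g\subset K\otimes_\Q\C$ by maps $\zeta\mapsto\varepsilon\zeta+x$, where $x\in K$ and $\varepsilon$ is a totally positive unit. The monodromy of an arc through $p$ is unipotent and non-trivial, so it is the translation by some $v\ne0$.

Suppose that $\Gamma_p$ consists of translations. Choose $\xi\in K$ such that $\operatorname{Tr}(\xi v)\ne0$ and $\operatorname{Tr}(\xi x)\in\Z$ for all these translations $x$. Then $\ell=\operatorname{Tr}(\xi\zeta)$ contradicts Lemma \ref{hartogs}. So some multiplier $\varepsilon$ is different from $1$. It is irrational, and hence $\Q[\varepsilon]=K$. The group $\Gamma$ contains the translations by $\varepsilon^jv$ for all $j$, and these generate a lattice in $K$.

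Finally, $\Gamma$ is the monodromy group of a family of abelian varieties over $Z^{\mathrm{sm}}$, so it acts semisimply on $K^2=\Q^{2g}$ \cite[4.2.6]{De71}. It therefore has no non-trivial normal unipotent subgroup, and so it does not fix the cusp. Conjugating the translations by an element which moves the cusp gives a lattice in an opposite unipotent radical. Theorem \ref{RV} completes the proof.\qed

\end{document}
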